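\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\pO}{\partial\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Pc}{\mathcal{P}_N}
\newcommand{\sfB}{\mathsf{B}}
\newcommand{\sfC}{\mathsf{C}}
\DeclareMathOperator{\Harm}{Harm}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\theoremstyle{plain}
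\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Harmonic maps with generic continuous data]{Dirichlet problem for harmonic maps with generic continuous data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Harmonic maps, large boundary data, homotopy classes, boundary layers, $h$-principle}

\begin{abstract}
Harmonic maps from a bounded smooth domain $\Omega\subset\R^d$, $d\ge2$, into a round sphere or any other symmetric space of compact type are considered, with no restriction on the size of the boundary data. We prove that every null-homotopic map on $\Ob$ can be deformed into a smooth harmonic map while moving its boundary values by an arbitrarily small uniform amount. If $\Omega$ is a ball, or is strictly star-shaped, then for generic continuous boundary data every homotopy class of extensions contains classical solutions of the Dirichlet problem, and these solutions are dense in the space of all harmonic maps on $\Omega$. Genericity cannot be dropped. The method is nonvariational and uses boundary layers made of harmonic two-spheres.
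\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements of main results}\label{S1}

The subject of this paper is the existence of smooth harmonic maps whose boundary values are large and merely continuous. Throughout, $\Omega\subset\R^d$, $d\ge2$, is a bounded domain with smooth boundary, and $N$ is a smooth closed connected Riemannian manifold of positive dimension, isometrically embedded in $\R^m$. Critical points of the energy
\[
E(u)=\frac12\int_\Omega|\nabla u|^2\,dx
\]
among maps into $N$ satisfy
\begin{equation}\label{E}
\Delta u+\Gamma(u)(\nabla u,\nabla u)=0\quad\text{in }\Omega,
\end{equation}
where $\Gamma$ is the second fundamental form of $N$. We impose the condition
\begin{equation}\label{D}
u=f\quad\text{on }\pO,
\end{equation}
and call $u$ a \emph{classical solution} if it belongs to $C^\infty(\Omega,N)\cap C(\Ob,N)$. For such a solution to exist, $f$ must have a continuous extension $F:\Ob\to N$. The basic question, which is the boundary version of the problem of Eells and Sampson \cite{ES}, is whether $F$ can be deformed into a classical solution while $f$ is kept fixed.

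Hamilton \cite{Ha} gave a positive answer for targets of nonpositive curvature. Data with values in a small convex ball were treated by Hildebrandt, Kaul and Widman \cite{HKW}, and the solution with values in that ball is unique \cite{JK1}. For maps from a disc into $\Sp^2$, Brezis and Coron \cite{BC} and Jost \cite{J1} found a second, large solution, and the homotopy classes which contain minimizers are understood \cite{So,Ku}; see also \cite{GHHLW}.

Much less is known for $d\ge3$ and positively curved targets. Minimization does not retain the homotopy class \cite{Wh}. Minimizers into $\Sp^k$ are smooth in a range of low dimensions \cite{ScU,Li1}, and for generic data when $d=7$ and $k\ge7$ \cite{Li2}. On the other hand, they can be singular for degree zero maps $\partial B^3\to\Sp^2$ \cite{HL}. This observation led to the theory of relaxed energies \cite{BBC}; we refer to \cite{Ri2,DWW} for recent accounts of the smooth extension problem. Weak solutions are plentiful, but they may be discontinuous \cite{Ri1,Zi}. There are also genuine obstructions. On the unit ball $B$, a solution which is smooth up to the boundary satisfies
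\begin{equation}\label{Poh}
(d-2)\int_B|\nabla u|^2=\int_{\partial B}\big(|\nabla_{\tan}f|^2-|\partial_ru|^2\big),
\end{equation}
and constant data admit only constant solutions \cite{Le,KW}.

Our starting point is the work of Diebou Yomgne and Koch \cite{DK}. They solved \eqref{E}--\eqref{D} for data which are small in $L^\infty$ or $BMO$, and for small perturbations of the boundary values of a strictly stable smooth harmonic map. They asked whether the restriction on the size of the data can be relaxed. We show that for spheres, in all dimensions, the lack of regularity of the data is itself a source of classical solutions. For a typical continuous datum there is no obstruction other than the existence of a continuous extension.

The targets we can treat are those which contain enough harmonic two-spheres. Let $\Ch=\C\cup\{\infty\}$ be the Riemann sphere.

\begin{definition}\label{defH}
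A \emph{family of spheres} on an open set $V\subset N$ is a smooth map $\omega:V\times\Ch\to N$ such that $\omega(y,\cdot)$ is harmonic and $\omega(y,0)=y$ for every $y\in V$. We say that $N$ has \emph{property} (H) if every $y_0\in N$ has a neighborhood with $n=\dim N$ families of spheres $\omega^1,\dots,\omega^n$ for which the vectors $\frac{d}{ds}\big|_{s=0}\omega^i(y_0,s)$, $s\in\R$, form a basis of $T_{y_0}N$.
\end{definition}

Property (H) holds for the round spheres $\Sp^k$, $k\ge2$, and for all symmetric spaces of compact type. It also holds for any metric on $\Sp^2$ and any K\"ahler metric on $\C\mathbb P^k$. See Lemma \ref{examples}.

Let $\Harm(\Omega)$ be the space of smooth harmonic maps $\Omega\to N$, with the topology of locally uniform convergence. Let $\Harm(\Ob)$ consist of those which extend harmonically to a neighborhood of $\Ob$. For $F,G\in C(\Ob,N)$ we write
\[
F\sim_\eps G
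\]
if there is a homotopy $(H_s)_{0\le s\le1}$ from $F$ to $G$ such that, for every $x\in\pO$, the path $s\mapsto H_s(x)$ has diameter less than $\eps$ in $\R^m$. In particular, $|F-G|<\eps$ on $\pO$.

Our main results are the following.

\begin{theorem}\label{theo1}
Assume that $N$ has property {\rm(H)}. Let $v\in\Harm(\Ob)$, for instance a constant, and let $F\in C(\Ob,N)$ be freely homotopic to $v$. For every $\eps>0$ and every compact set $K\subset\Omega$ there exists $u\in\Harm(\Ob)$ such that
\[
u\sim_\eps F\qquad\text{and}\qquad\sup_K|u-v|<\eps .
\]
\end{theorem}

Call $\Omega$ \emph{strictly star-shaped} if $s\Ob\subset\Omega$ for all $0<s<1$. Let $\Bc$ be the set of continuous maps $\pO\to N$ which extend continuously to $\Ob$. It is a complete metric space for the uniform distance.

\begin{theorem}\label{theo2}
Assume that $N$ has property {\rm(H)} and that $\Omega$ is strictly star-shaped. Then problem \eqref{E}--\eqref{Dir} has a classical solution for all $f$ in an open dense subset of $\Bc$. Moreover, there is a dense $G_\delta$ set $\Gc\subset\Bc$ such that, for every $f\in\Gc$ and every continuous extension $F:\Ob\to N$ of $f$:
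\begin{enumerate}
\item there are infinitely many classical solutions which are homotopic to $F$ relative to $\pO$;
\item these solutions form a dense subset of $\Harm(\Omega)$.
\end{enumerate}
\end{theorem}

To our knowledge, for $d\ge3$ and spherical targets, no existence theorem for smooth harmonic maps in prescribed homotopy classes was available without a symmetry or size assumption. Even data close to a constant behave very differently from what the small data theory suggests.

\begin{corollary}\label{cor}
Let $N$ have property {\rm(H)}, let $B\subset\R^d$ be the unit ball, and let $U\subset N$ be a geodesic ball of arbitrarily small radius.
\begin{enumerate}
\item Every element of $\pi_d(N,U)\cong\pi_d(N)$ is represented by a smooth harmonic map $(\overline B,\partial B)\to(N,U)$.
\item For generic continuous $f:\partial B\to U$, problem \eqref{E}--\eqref{D} has infinitely many classical solutions.
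\end{enumerate}
\end{corollary}

The first statement is Theorem \ref{theo1} for maps $F$ which are constant on $\partial B$. The second is contained in Theorem \ref{theo2}. It shows that the uniqueness result of \cite{DK}, which concerns small solutions, does not extend to all classical solutions, however small the data are in $L^\infty$.

\begin{remark}\label{sharp}
We comment on the hypotheses, taking $\Omega=B$.
\begin{itemize}
\item Genericity is needed. Constant data have no solution in a nontrivial class. For $d\ge7$ the datum $f(x)=(x,0)\in\Sp^d$ has no classical solution at all. Indeed, $(x/|x|,0)$ minimizes the energy \cite{JK2}, so \eqref{Poh} would give $\partial_ru=0$ on $\partial B$, and then $u=(x/|x|,0)$ by unique continuation.
\item Roughness is needed. If $d\ge3$ and $f$ is smooth, then \eqref{Poh} bounds the energy of all classical solutions. Hence assertion (2) of Theorem \ref{theo2} fails for every smooth datum.
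\item Some assumption on $N$ is needed. For nonpositively curved targets the solution in each relative homotopy class is unique.
\end{itemize}
Theorem \ref{theo2} does not decide solvability for a given datum, and we do not know whether it holds in a H\"older topology.
\end{remark}

The mechanism behind Theorem \ref{theo1} is that meromorphic functions do not obey the maximum principle. A function with a row of poles at distance $\ell$ from the real axis can be close to $1$ on a real interval and close to $0$ at distances much larger than $\ell$. Composing it with a harmonic sphere gives an almost harmonic layer, which changes the boundary values by a definite amount and hardly affects the interior. This layer may be degenerate or unstable. We can nevertheless correct it to an exact solution, because no boundary condition is imposed on the correction.

Several ideas are borrowed. The use of holomorphic spheres to produce large solutions goes back to \cite{BC,J1}. The successive insertion of oscillating layers follows the pattern of Nash's corrugations \cite{Na,Gr}. Deducing solvability from unique continuation for the adjoint is the duality method of Lax and Malgrange \cite{La,Ma}. The perturbation argument in Section \ref{S4} is a variant of that in \cite[Section 4]{DK}, with a norm modelled on the one used for quadratic backward stochastic equations in \cite{Te}.

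\section{Preliminaries and auxiliary results}\label{S2}

\subsection{Reformulation of the problem}\label{reform}

Let $P(y)$ be the orthogonal projection of $\R^m$ onto $T_yN$. We extend $\Gamma(y)$ to $\R^m\times\R^m$ by first projecting its arguments, so that it always takes normal values. The tension of a map $u$ into $N$ is
\[
\tau(u)=\Delta u+\Gamma(u)(\nabla u,\nabla u)=P(u)\Delta u .
\]
Recall that a continuous $W^{1,2}_{loc}$ solution of $\tau(u)=0$ is smooth \cite{J2}.

For $y\in N$ and small $\xi\in T_yN$ there is a unique small normal vector $\nu(y,\xi)$ with $y+\xi+\nu(y,\xi)\in N$. It depends smoothly on $(y,\xi)$ and is $O(|\xi|^2)$. Fix a smooth map $u_0$ into $N$, put $P=P(u_0)$ and $P^\perp=I-P$, and let
\begin{equation}\label{chart}
u=u_0+\xi+\nu(u_0,\xi),\qquad \xi=P\xi\ \text{ small}.
\end{equation}
Since $\R^m=T_{u_0}N\oplus(T_uN)^\perp$, the map $u$ is harmonic if and only if $P\tau(u)=0$. This remains true in the weak sense for $\xi\in W^{1,2}_{loc}$, as one sees by splitting the test fields accordingly.

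The identity $P\nu=0$ gives $P\Delta\nu=-2\nabla P\cdot\nabla\nu-(\Delta P)\nu$. The equation for $\xi$ is therefore semilinear:
\begin{equation}\label{semi}
P\tau(u)=\tau(u_0)+\Lc\xi-\Qc(\xi),\qquad
\Lc\xi=P\Delta\xi+P\big(D\Gamma(u_0)\xi\big)(\nabla u_0,\nabla u_0).
\end{equation}
If $u_0$ is harmonic, $\Lc$ is its Jacobi operator. The remainder $\Qc(\xi)$ is tangent along $u_0$ and vanishes to second order at $(\xi,\nabla\xi)=0$. It is a sum of terms which are linear in $\nabla^2u_0$ or quadratic in $(\nabla u_0,\nabla\xi)$, with coefficients depending smoothly on $(u_0,\xi)$.

Let $\varrho$ be a positive function for which $\varrho|\nabla u_0|+\varrho^2|\nabla^2u_0|$ is bounded, and write $\langle\xi\rangle=|\xi|+\varrho|\nabla\xi|$. The structure just described gives, for small $|\xi|$ and $|\xi'|$,
\begin{equation}\label{Qlip}
\varrho^2|\Qc(\xi)-\Qc(\xi')|\le C\big(\langle\xi\rangle+\langle\xi'\rangle\big)\langle\xi-\xi'\rangle
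+C\big(\langle\xi\rangle+\langle\xi'\rangle\big)^2|\xi-\xi'| .
\end{equation}

It is convenient to extend $\Lc$ to all $\R^m$-valued functions by
\begin{equation}\label{L}
L\xi=\Lc(P\xi)+P^\perp\Delta(P^\perp\xi)=\Delta\xi+\sfB\cdot\nabla\xi+\sfC\xi .
\end{equation}
Here $\sfB$ is linear in $\nabla u_0$, and $\sfC$ is the sum of a term linear in $\nabla^2u_0$ and a term quadratic in $\nabla u_0$. The coefficients are smooth functions of $u_0$. If $h$ is tangent along $u_0$ and $L\xi=h$, then $\Lc(P\xi)=h$.

\subsection{Estimates for compactly supported functions}

We need two facts in $L^1$. The first is a stable form of unique continuation.

\begin{lemma}\label{uc}
For all $A,\eta>0$ there is a constant $C$ with the following property. Let $\psi\in C^\infty(\overline{B_3},\R^m)$ vanish on some unit ball contained in $B_2$. If $|\Delta\psi|\le A(|\psi|+|\nabla\psi|)+g$ with $g\ge0$, then
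\[
\|\psi\|_{W^{1,1}(B_2)}\le\eta\|\psi\|_{W^{1,1}(B_3)}+C\|g\|_{L^1(B_3)} .
\]
\end{lemma}

\begin{proof}
Otherwise there are $\psi_j$ and $g_j$ with $\|\psi_j\|_{W^{1,1}(B_2)}=1$, $\|\psi_j\|_{W^{1,1}(B_3)}\le1/\eta$ and $\|g_j\|_{L^1}\to0$. The functions $\Delta\psi_j$ are bounded in $L^1(B_3)$, so a subsequence converges in $W^{1,1}_{loc}(B_3)$ to some $\psi\ne0$. The limit vanishes on a unit ball and satisfies $|\Delta\psi|\le A(|\psi|+|\nabla\psi|)$ in the sense of measures. By bootstrapping, $\psi\in W^{2,p}_{loc}$ for all $p<\infty$. Unique continuation for this differential inequality \cite{Ar} gives $\psi=0$, a contradiction.
\end{proof}

Let $t(x)$ be the signed distance to $\pO$, positive in $\Omega$. For small $\ell>0$ put
\[
\Omega_\ell=\{t>-\ell\},\qquad\varrho(x)=\ell+|t(x)| .
\]
The distance from $x\in\Omega_{2\ell}$ to $\partial\Omega_{2\ell}$ is $\delta(x)=t(x)+2\ell$, and $\delta\le2\varrho$. For $s>0$ and $\psi\in C_c^\infty(\Omega_{2\ell},\R^m)$ set
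\[
\Sigma_s=\{0<\delta<s\},\qquad
M_s(\psi)=\int_{\Sigma_s}\big(s^{-2}|\psi|+s^{-1}|\nabla\psi|\big)\,dx .
\]

\begin{lemma}\label{hardy}
We have $M_s(\psi)\le C\|\Delta\psi\|_{L^1}$, where $C$ depends only on $\Omega$.
\end{lemma}

\begin{proof}
Choose $s_1>0$ such that $t$ is smooth and $s_1|\Delta t|\le1/2$ on $\{|t|\le s_1\}$. We may assume $2\ell\le s_1$. For $s\le s_1$ let $\phi=2s\delta-\delta^2$ on $\Sigma_s$ and $\phi=s^2$ on the rest of $\Omega_{2\ell}$. Then $\phi\in C^{1,1}$, $0\le\phi\le s^2$ and $-\Delta\phi\ge\mathbf 1_{\Sigma_s}$. Kato's inequality $\Delta|\psi|\ge-|\Delta\psi|$ yields
\[
\int_{\Sigma_s}|\psi|\le-\int|\psi|\,\Delta\phi\le s^2\|\Delta\psi\|_{L^1}.
\]
If $3s\le s_1$, cover $\Sigma_s$ by balls of radius $s$, centered in $\Sigma_s$, whose doubles have bounded overlap. Summing the interior estimates
\[
\int_{B_s}|\nabla\psi|\le C\int_{B_{2s}}\big(s|\Delta\psi|+s^{-1}|\psi|\big)
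\]
gives the bound for the gradient. If $3s>s_1$, it suffices to note that $\|\psi\|_{W^{1,1}}\le C\|\Delta\psi\|_{L^1}$, because $\psi$ is the Newtonian potential of $\Delta\psi$.
\end{proof}

\subsection{Correction of a boundary layer}

The next proposition is the analytic core of the paper. It requires no stability or nondegeneracy, either of the background or of the layer.

\begin{proposition}\label{correct}
Let $v$ be harmonic near $\overline{\Omega_{s_0}}$ for some $s_0>0$. For small $\ell$, let $u_\ell:\Omega_{s_0}\to N$ be smooth maps such that
\begin{equation}\label{layer}
|\nabla^j(u_\ell-v)|\le A\,\ell\varrho^{-1-j}\quad(j=0,1,2),\qquad
|\tau(u_\ell)|\le A\,\ell\varrho^{-2},
\end{equation}
with $A$ independent of $\ell$. Then for all sufficiently small $\ell$ there is a smooth harmonic map $u:\Omega_\ell\to N$ with
\[
|u-u_\ell|\le C\ell\log(1/\ell),
\]
where $C$ does not depend on $\ell$.
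\end{proposition}

\begin{proof}
Let $L$ and $L_v$ be the operators \eqref{L} associated with $u_\ell$ and $v$, and let $L^*$ and $L_v^*$ be their formal adjoints. By \eqref{layer} and the form of the coefficients,
\begin{equation}\label{diff}
|(L^*-L_v^*)\psi|\le C\big(\ell\varrho^{-3}|\psi|+\ell\varrho^{-2}|\nabla\psi|\big).
\end{equation}

\textbf{Step 1.} \emph{For $\psi\in C_c^\infty(\Omega_{2\ell},\R^m)$ and small $\ell$,}
\begin{equation}\label{apriori}
\|\Delta\psi\|_{L^1}\le C\|L^*\psi\|_{L^1}.
\end{equation}

After a fixed dilation and translation, $\Omega_{s_0}$ is contained in $B_2$ and is disjoint from a unit ball in $B_2$. Lemma \ref{uc} with $\eta=1/2$ then gives $\|\psi\|_{W^{1,1}}\le C\|L_v^*\psi\|_{L^1}$. Hence $\|\Delta\psi\|_{L^1}\le C\|L_v^*\psi\|_{L^1}$, and by \eqref{diff}
\begin{equation}\label{first}
\|\Delta\psi\|_{L^1}\le C\|L^*\psi\|_{L^1}+C\int\big(\ell\varrho^{-3}|\psi|+\ell\varrho^{-2}|\nabla\psi|\big).
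\end{equation}
Let $R\ge1$ and $s=R\ell$. By a dyadic decomposition and Lemma \ref{hardy}, the part of the last integral outside $\Sigma_s$ is at most
\[
\frac CR\sum_{j\ge0}2^{-j}M_{2^{j+1}s}(\psi)\le\frac CR\|\Delta\psi\|_{L^1}.
\]
The part over $\Sigma_s$ is at most $R^2M_s(\psi)$.

To estimate $M_s(\psi)$, take a maximal $s$-separated set $\{x_i\}$ in $\partial\Omega_{2\ell}$. The balls $B_{2s}(x_i)$ cover $\Sigma_s$, and the balls $B_{3s}(x_i)$ have bounded overlap. If $R\ell$ is small, each $B_{2s}(x_i)$ contains a ball of radius $s$ outside $\Omega_{2\ell}$, on which $\psi=0$. Moreover,
\[
|\Delta\psi|\le CR^2\big(s^{-2}|\psi|+s^{-1}|\nabla\psi|\big)+|L^*\psi| .
\]
We apply Lemma \ref{uc} to the rescaled functions $\psi(x_i+s\,\cdot)$ and sum over $i$. For every $\eta>0$ this gives
\[
M_s(\psi)\le C\eta M_{3s}(\psi)+C_{R,\eta}\|L^*\psi\|_{L^1}.
\]
Using Lemma \ref{hardy} once more, we obtain from \eqref{first}
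\[
\|\Delta\psi\|_{L^1}\le C_{R,\eta}\|L^*\psi\|_{L^1}+C\big(R^{-1}+R^2\eta\big)\|\Delta\psi\|_{L^1},
\]
with $C$ independent of $R$, $\eta$ and $\ell$. Choosing first $R$ and then $\eta$ proves \eqref{apriori}.

\textbf{Step 2.} \emph{The linear equation.} Define
\[
\|\xi\|_{\X}=\sup_{\Omega_\ell}\big(|\xi|+\varrho|\nabla\xi|\big),\qquad
\|h\|_{\Y}=\sup_{\Omega_\ell}\varrho^2|h| .
\]
We claim that for every bounded $h$ on $\Omega_\ell$ which is tangent along $u_\ell$, there is a tangent field $\xi\in C^1(\overline{\Omega_\ell})$ with
\begin{equation}\label{inverse}
\Lc\xi=h\ \text{ in }\Omega_\ell,\qquad\|\xi\|_{\X}\le\Lambda\|h\|_{\Y},\qquad\Lambda=C\log(1/\ell).
\end{equation}

Extend $h$ by zero. Summing Lemma \ref{hardy} over the $O(\log(1/\ell))$ dyadic scales between $\ell$ and the diameter of $\Omega$, and using \eqref{apriori}, we get
\[
\Big|\int h\cdot\psi\Big|\le\|h\|_{\Y}\int\varrho^{-2}|\psi|\le C\log(1/\ell)\,\|h\|_{\Y}\|L^*\psi\|_{L^1}
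\]
for all $\psi\in C_c^\infty(\Omega_{2\ell},\R^m)$. By the Hahn--Banach theorem, the functional $L^*\psi\mapsto\int h\cdot\psi$ is represented by a function $\xi\in L^\infty(\Omega_{2\ell})$ of norm at most $C\log(1/\ell)\|h\|_{\Y}$. Thus $L\xi=h$ in the sense of distributions.

For $x\in\overline{\Omega_\ell}$ the ball $B_{\varrho(x)/4}(x)$ lies in $\Omega_{2\ell}$, and $\varrho|\sfB|+\varrho^2|\sfC|\le C$. Interior $W^{2,p}$ estimates on these balls show that $\xi$ is $C^1$ and give the bound for $\varrho|\nabla\xi|$. Replacing $\xi$ by $P\xi$ proves \eqref{inverse}.

\textbf{Step 3.} \emph{The nonlinear equation.} By \eqref{Qlip}, on a small ball of $\X$ we have
\[
\|\Qc(\xi)-\Qc(\xi')\|_{\Y}\le C\big(\|\xi\|_{\X}+\|\xi'\|_{\X}\big)\|\xi-\xi'\|_{\X}.
\]
Set $\xi_0=0$, and use \eqref{inverse} to solve successively
\[
\Lc\xi_1=-\tau(u_\ell),\qquad\Lc(\xi_{j+1}-\xi_j)=\Qc(\xi_j)-\Qc(\xi_{j-1})\quad(j\ge1).
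\]
Then $\|\xi_1\|_{\X}\le A\Lambda\ell$. Since $\Lambda^2\ell\to0$, induction gives $\|\xi_{j+1}-\xi_j\|_{\X}\le2^{-j}\|\xi_1\|_{\X}$ for small $\ell$. The limit $\xi$ satisfies $\|\xi\|_{\X}\le2A\Lambda\ell$ and $\tau(u_\ell)+\Lc\xi-\Qc(\xi)=0$. By \eqref{semi}, formula \eqref{chart} defines a weakly harmonic map of class $C^1$ on $\Omega_\ell$. It is therefore smooth.
\end{proof}

\subsection{Homotopies and harmonic spheres}

Fix $\delta_N>0$ such that the nearest point projection $\Pc$ is smooth and satisfies $|D\Pc|\le2$ on the $\delta_N$-neighborhood of $N$. The relation $\sim_\eps$ is symmetric and has the following properties.
\begin{enumerate}
\item[(a)] If $F\sim_\eps G$ and $G\sim_{\eps'}G'$, then $F\sim_{\eps+\eps'}G'$.
\item[(b)] If $\|F-G\|_{L^\infty}<\eps\le\delta_N$, then $F\sim_{2\eps}G$.
\item[(c)] If $F\sim_{\delta_N}G$ and $F=G$ on $\pO$, then $F$ and $G$ are homotopic relative to $\pO$.
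\end{enumerate}
For (b), project the linear homotopy. For (c), contract the boundary loops by $\Pc((1-r)H_s(x)+rF(x))$, $0\le r\le1$, and use the homotopy extension property.

\begin{lemma}\label{examples}
Property {\rm(H)} holds for $\Sp^k$ with $k\ge2$, for every symmetric space of compact type, for $\C\mathbb P^k$ with any K\"ahler metric, and for $\Sp^2$ with any metric.
\end{lemma}

\begin{proof}
On $\Sp^k$ take a local orthonormal frame $e_1,\dots,e_k$, put $e_{k+1}=e_1$, and set
\[
\omega^i(y,w)=\frac{(1-|w|^2)\,y+2\operatorname{Re}w\;e_i(y)+2\operatorname{Im}w\;e_{i+1}(y)}{1+|w|^2}.
\]

Property (H) passes to products and to quotients by Riemannian coverings. For symmetric spaces we may therefore assume that $N$ is irreducible and simply connected. Since $N$ is not contractible, there is a nonconstant harmonic map $\omega_0:\Ch\to N$ \cite{SaU}. After composing with a M\"obius transformation and an isometry, we have $\omega_0(0)=y_0$ and $e=\frac d{ds}\big|_{s=0}\omega_0(s)\ne0$. The isotropy group of $y_0$ acts irreducibly, so it contains elements $k_1,\dots,k_n$ which map $e$ to a basis. Take $\omega^i(y,\cdot)=g(y)k_i\,\omega_0$, where $g(y)$ is a smooth local family of isometries with $g(y)y_0=y$ and $g(y_0)=\mathrm{id}$.

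On $\C\mathbb P^k$ use projective lines. They are holomorphic, hence harmonic for every K\"ahler metric. By uniformization, the case $k=1$ covers all metrics on $\Sp^2$.
\end{proof}

\section{Proof of the approximation theorem}\label{S3}

\subsection{A single boundary layer}

For $x$ near $\pO$, let $\bar x$ be the nearest point of $\pO$. Fix $x_0\in\pO$ and a radius $r$ smaller than the injectivity radius of $\pO$. Put
\[
\theta(x)=\dist_{\pO}(\bar x,x_0),\qquad
D=\{x\in\pO:\theta\le r\},\qquad D^*=\{x\in\pO:0<\theta<r\}.
\]
We call $D$ a \emph{boundary disc}.

Let $\omega$ be a family of spheres on $V$, and let $a\ge0$ be a continuous function with compact support in $D^*$. Suppose that $G\in C(\Ob,N)$ satisfies $G(D)\subset V$. Choose $t_0>0$ so small that $G$ maps the box
\[
Q=\{x:\ \bar x\in D,\ 0\le t(x)\le t_0\}
\]
into $V$, and choose $\kappa\in C_c^\infty((-t_0,t_0),[0,1])$ equal to $1$ near $0$. Define
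\[
G^a(x)=\omega\big(G(x),\kappa(t(x))\,a(\bar x)\big)\ \text{ on }Q,\qquad G^a=G\ \text{ elsewhere}.
\]
We say that $G^a$ is obtained from $G$ by a \emph{move}. Its boundary values, and its homotopy class relative to $\pO$, do not depend on $t_0$ or $\kappa$.

\begin{proposition}\label{move}
Let $v\in\Harm(\Ob)$ with $v(D)\subset V$. For every $\eps>0$ and every compact $K\subset\Omega$ there is $u\in\Harm(\Ob)$ such that $u\sim_\eps v^a$ and $\sup_K|u-v|<\eps$.
\end{proposition}

\begin{proof}
Take $t_0$ so small that $v$ is harmonic near $\overline{\Omega_{t_0}}$ and maps $\{\bar x\in D,\ |t|\le t_0\}$ into $V$. Choose $0<\theta_1<\theta_2<r$ with $\supp a\subset\{\theta_1<\theta<\theta_2\}$.

Let $\sigma\in(0,1)$, to be fixed at the end. Choose $b\in C_c^\infty(D^*)$ with
\[
b\ge0,\qquad|b-a|\le\sigma,\qquad b>0\ \text{ on }\{\theta_1\le\theta\le\theta_2\},
\]
and put $\beta(x)=\kappa(t(x))\,b(\bar x)$. In Steps 1 and 2 the constants may depend on $\sigma$ and $b$, but not on $\ell$.

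\textbf{Step 1.} \emph{The profile.} Let $z_j=j\sigma\ell$, and define the rational function
\[
W_\ell(z)=\frac\sigma\pi\sum_{\theta_1\le z_j\le\theta_2}\frac{\ell^2}{\ell^2+(z-z_j)^2},\qquad z\in\C .
\]
For real $z$, the same sum taken over all $j\in\mathbb Z$ is a Riemann sum of mesh $\sigma$ for $\frac1\pi\int_\R(1+s^2)^{-1}ds=1$. The integrand has total variation $2/\pi<1$. Hence
\begin{equation}\label{real}
\begin{gathered}
0<W_\ell\le1+\sigma\quad\text{on }\R,\\
|W_\ell-1|\le\sigma+O(\ell)\quad\text{on compact subsets of }(\theta_1,\theta_2).
\end{gathered}
\end{equation}

The poles of $W_\ell$ are the points $z_j\pm i\ell$. They are simple, with residues of modulus $\sigma\ell/2\pi$. Within distance $\sigma\ell/2$ of a pole, $W_\ell$ differs from its principal part by at most $C$. So there is $c>0$, independent of $\ell$, such that $|W_\ell|\ge1$ within distance $4c\ell$ of the poles.

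At distance at least $c\ell$ from the poles we have, with $\rho=\ell+|\operatorname{Im}z|$,
\[
|W_\ell(z)|\le C\sum_{j\in\mathbb Z}\frac{\ell^2}{\rho^2+(\operatorname{Re}z-z_j)^2}\le C\,\frac\ell\rho .
\]
Cauchy's estimates now give, for $k=0,1,2$,
\begin{equation}\label{Wbounds}
\begin{aligned}
|W_\ell^{(k)}|&\le C\ell\rho^{-1-k}&&\text{at distance at least $2c\ell$ from the poles},\\
|(1/W_\ell)^{(k)}|&\le C\ell^{-k}&&\text{within distance $2c\ell$ of a pole}.
\end{aligned}
\end{equation}

\textbf{Step 2.} \emph{The approximate solution.} Introduce the complex coordinate $\zeta=\theta+it$. It is smooth near $\supp\beta$, where
\begin{equation}\label{conformal}
|\nabla t|=1,\qquad\nabla t\cdot\nabla\theta=0,\qquad|\nabla\theta|^2=1+O(|t|).
\end{equation}
Set
\[
\phi(x,z)=\omega\big(v(x),\beta(x)W_\ell(z)\big),\qquad u_\ell(x)=\phi(x,\zeta(x))
\]
near $\supp\beta$, and $u_\ell=v$ elsewhere in $\Omega_{t_0}$. For small $\ell$, the points $x$ for which $\zeta(x)$ is within $2c\ell$ of a pole lie in a fixed compact subset of $\{\beta>0\}$. Thus $u_\ell$ is smooth.

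We claim that at $z=\zeta(x)$
\begin{equation}\label{phibounds}
\big|\nabla_x^j\nabla_z^k\big(\phi(x,z)-v(x)\big)\big|\le C\ell\varrho(x)^{-1-k},\qquad j+k\le2 .
\end{equation}
Away from the poles this follows from the first line of \eqref{Wbounds} and from $\omega(y,0)=y$. Near a pole we have $\varrho\approx\ell$, and we use the second line of \eqref{Wbounds} in the chart $1/w$ of $\Ch$. The chain rule now gives the first condition in \eqref{layer}.

By \eqref{conformal} and \eqref{phibounds}, and since $|t|\le\varrho$,
\[
\Delta u_\ell=\Delta v+(\Delta_z\phi)(x,\zeta(x))+O(\ell\varrho^{-2}).
\]
For fixed $x$, the map $z\mapsto\phi(x,z)$ is a harmonic sphere composed with a holomorphic map. It is therefore harmonic, so $P(u_\ell)\Delta_z\phi=0$. Since $v$ is harmonic,
\[
P(u_\ell)\Delta v=\big(P(u_\ell)-P(v)\big)\Delta v=O(\ell/\varrho).
\]
Hence $|\tau(u_\ell)|\le C\ell\varrho^{-2}$, which is the second condition in \eqref{layer}.

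\textbf{Step 3.} \emph{The homotopy class.} The box $Q$ is a topological $d$-ball. The map
\[
w=\beta\,W_\ell(\zeta):Q\to\Ch
\]
is continuous. It is real on the face $D$ and zero on the rest of $\partial Q$. We show that it is homotopic, relative to $\partial Q$, to a real-valued function. By the compression criterion, it suffices to deform it into $\R$ through maps of pairs $(Q,\partial Q)\to(\Ch,\R)$.

First deform $b$ linearly into a nonnegative function of $\theta$ alone, compactly supported in $(0,r)$ and positive on $[\theta_1,\theta_2]$. After this deformation, $w$ factors through the map
\[
(\theta,t):Q\to[0,r]\times[0,t_0].
\]
This map sends $\partial Q$ into the union of the three sides $\{t=0\}$, $\{t=t_0\}$ and $\{\theta=r\}$, on which the values of $w$ are real. The rectangle deformation retracts onto these three sides, and the claim follows.

Let $\widetilde w:Q\to\R$ be the resulting function. As $v(Q)\subset V$, the map $u_\ell=\omega(v,w)$ is homotopic relative to $\partial Q$ to $\omega(v,\widetilde w)$. Now join $\widetilde w$ linearly to $\kappa a$. Both functions vanish on $\partial Q\setminus D$. On $D$, \eqref{real} gives for small $\ell$
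\[
|\widetilde w-a|=|b\,W_\ell(\theta)-a|\le|b-a|\,W_\ell(\theta)+a\,|W_\ell(\theta)-1|\le2\sigma\big(1+\|a\|_{L^\infty}\big).
\]
Consequently $u_\ell\sim_{C_0\sigma}v^a$, where $C_0$ depends only on $\omega$, $v$ and $a$.

Fix $\sigma$ with $C_0\sigma<\eps/2$, and let $u$ be the harmonic map given by Proposition \ref{correct}. As $\ell\to0$, we have $u-u_\ell\to0$ uniformly on $\Ob$ and $u_\ell-v\to0$ uniformly on $K$. Properties (a) and (b) finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{theo1}}

Call $G\in C(\Ob,N)$ \emph{attainable} if, for every $\eps>0$ and every compact $K\subset\Omega$, there is $u\in\Harm(\Ob)$ with $u\sim_\eps G$ and $\sup_K|u-v|<\eps$. The set $\mathcal A$ of attainable maps contains $v$ and is invariant under homotopies relative to $\pO$. It is closed in $C(\Ob,N)$ by (a) and (b). A free homotopy class is connected, so it remains to prove that $\mathcal A$ is open.

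\textbf{Step 1.} \emph{Moves preserve $\mathcal A$.} Let $G\in\mathcal A$ with $G(D)\subset V$. Choose $u\in\Harm(\Ob)$ with $\sup_K|u-v|<\eps$ and $u\sim_\eps G$, through a homotopy $H_s$. If $\eps$ is small, the sets $H_s(D)$ lie in a fixed compact subset of $V$. If $t_0$ is small enough, all the maps $H_s$ send $Q$ into $V$. The homotopy $(H_s)^a$ then shows that $u^a\sim_{C\eps}G^a$, with $C$ independent of $\eps$.

Proposition \ref{move}, applied to $u$, gives $u'\in\Harm(\Ob)$ with $u'\sim_\eps u^a$ and $\sup_K|u'-u|<\eps$. Thus $u'\sim_{(C+1)\eps}G^a$ and $\sup_K|u'-v|<2\eps$. Hence $G^a\in\mathcal A$.

\textbf{Step 2.} \emph{Small changes of the boundary values are compositions of moves.} Given families $\omega^1,\dots,\omega^n$ as in Definition \ref{defH}, put
\[
\Phi(y,s)=\omega^n\big(\cdots\omega^2(\omega^1(y,s_1),s_2)\cdots,s_n\big),\qquad s\in\R^n\ \text{small}.
\]
Then $\Phi(y,0)=y$, and $D_s\Phi(y,0)$ is invertible for $y$ in a neighborhood $V$ of $y_0$. For $y$ in a compact subset of $V$ and $y'\in N$ close to $y$, the equation $\Phi(y,s)=y'$ therefore has a small solution $s(y,y')$. It is continuous in $(y,y')$, and $s(y,y)=0$.

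Let $G\in\mathcal A$. Choose finitely many boundary discs $D_1,\dots,D_J$ such that the sets $D_j^*$ cover $\pO$ and $G$ maps $D_j$ into such a neighborhood $V_j$. Let $\{\chi_j\}$ be a partition of unity with $\supp\chi_j\subset D_j^*$. For $G'$ uniformly close to $G$, define maps $\pO\to N$ by
\[
g_j=\Pc\big(G+(\chi_1+\dots+\chi_j)(G'-G)\big),\qquad0\le j\le J .
\]
Then $g_0=G|_{\pO}$ and $g_J=G'|_{\pO}$. On $D_j$ we have $g_j=\Phi_j(g_{j-1},s)$, where $s=s(g_{j-1},g_j)$ is small, continuous and supported in $\supp\chi_j$. Outside $D_j$ we have $g_j=g_{j-1}$.

Write $s_i=s_i^+-s_i^-$. Perform the move with family $\omega^i$ and amplitude $s_i^+$, and then the move with family $(y,w)\mapsto\omega^i(y,-w)$ and amplitude $s_i^-$. At each point one of the two amplitudes vanishes, so together these moves replace a boundary value $y$ by $\omega^i(y,s_i)$. Thus $2n$ moves lead from $g_{j-1}$ to $g_j$. They are all admissible, because the intermediate boundary values stay close to those of $G$.

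After $2nJ$ moves we reach a map $G''$ with $G''=G'$ on $\pO$. It belongs to $\mathcal A$ by Step 1. All the amplitudes tend to zero as $G'\to G$, so $G''\sim_{\delta_N}G'$ if $G'$ is close enough to $G$. By (c), $G'\in\mathcal A$. This proves that $\mathcal A$ is open. \qed

\section{Generic data in star-shaped domains}\label{S4}

Theorem \ref{theo1} provides a dense set of solvable data. To prove Theorem \ref{theo2}, we show that the solutions can be chosen so that they persist under uniformly small perturbations of the data. A map $u_0\in\Harm(\Ob)$ is called \emph{nondegenerate} if its Jacobi operator $\Lc$ has no nonzero kernel element vanishing on $\pO$.

\subsection{Function spaces and linear estimates}

Let $\Hc$ be the harmonic extension operator of $\Omega$. Let $\Nc$ be the Green operator, so that $-\Delta\Nc h=h$ in $\Omega$ and $\Nc h=0$ on $\pO$. Set
\[
\|\xi\|_{\W}=\|\xi\|_{L^\infty}+\big\|\Nc(|\nabla\xi|^2)\big\|_{L^\infty}^{1/2},\qquad
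\|h\|_{\Z}=\big\|\Nc|h|\big\|_{L^\infty}.
\]
Let $\W$ and $\Z$ be the completions of $C^1(\Ob,\R^m)$ and $L^\infty(\Omega,\R^m)$ in these norms. Since the Green function is positive, we have $\W\subset C(\Ob)\cap W^{1,2}_{loc}(\Omega)$ and $\Z\subset L^1_{loc}(\Omega)$. These are Green function versions of the Carleson measure spaces in \cite{DK}.

\begin{lemma}\label{linear}
The operators $\Hc:C(\pO,\R^m)\to\W$ and $\Nc:\Z\to\W$ are bounded. If $\sfB$ and $\sfC$ are smooth on $\Ob$, then $T\xi=\Nc(\sfB\cdot\nabla\xi+\sfC\xi)$ defines a compact operator on $\W$, with range in $W_0^{1,p}(\Omega)$ for every $p<\infty$.
\end{lemma}

\begin{proof}
For smooth $g$, the identity $\Delta|\Hc g|^2=2|\nabla\Hc g|^2$ gives
\[
2\Nc(|\nabla\Hc g|^2)=\Hc(|g|^2)-|\Hc g|^2\le\|g\|_{L^\infty}^2 .
\]
For bounded $h$, the function $w=\Nc h$ belongs to $C^1(\Ob)$ and satisfies $|w|\le\|h\|_{\Z}$. Moreover,
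\[
2\Nc(|\nabla w|^2)=2\Nc(w\cdot h)-|w|^2\le2\|h\|_{\Z}^2 .
\]
The first assertion follows by density.

Let $p>d$. Writing $\sfB\cdot\nabla\xi$ as a divergence plus a term of order zero, we get $\|T\xi\|_{W^{1,p}_0}\le C\|\xi\|_{L^p}$. The space $W^{1,p}(\Omega)$ embeds in $\W$, because the Green function is uniformly bounded in $L^{p/(p-2)}$. Finally, bounded subsets of $\W$ are bounded in $L^\infty$ and in $W^{1,2}_{loc}$, so they are precompact in $L^p$. Hence $T$ is compact.
\end{proof}

\begin{proposition}\label{open}
Let $u_0\in\Harm(\Ob)$ be nondegenerate. If $f\in C(\pO,N)$ is uniformly close enough to $u_0|_{\pO}$, then \eqref{E}--\eqref{D} has a classical solution $u$ with
\[
\|u-u_0\|_{L^\infty(\Omega)}\le C\|f-u_0\|_{L^\infty(\pO)} .
\]
\end{proposition}

\begin{proof}
We use the notation of Section \ref{reform}, and let $T$ be the operator of Lemma \ref{linear} with the coefficients in \eqref{L}. If $\xi=T\xi$, then $L\xi=0$ and $\xi$ vanishes on $\pO$. Nondegeneracy gives $P\xi=0$. Testing $P^\perp\Delta(P^\perp\xi)=0$ with $P^\perp\xi$ gives $P^\perp\xi=0$. By the Fredholm alternative, $I-T$ is invertible on $\W$.

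Estimate \eqref{Qlip} with $\varrho=1$ and the Cauchy--Schwarz inequality show that $\xi\mapsto\Qc(P\xi)$ maps a small ball of $\W$ into $\Z$, and that
\[
\|\Qc(P\xi)-\Qc(P\xi')\|_{\Z}\le C\big(\|\xi\|_{\W}+\|\xi'\|_{\W}\big)\|\xi-\xi'\|_{\W}.
\]
Put $g=P(f-u_0)$ on $\pO$, so that $f=u_0+g+\nu(u_0,g)$. If $g$ is small, the contraction principle gives a solution of
\[
\xi=(I-T)^{-1}\big(\Hc g-\Nc\Qc(P\xi)\big)
\]
with $\|\xi\|_{\W}\le C\|g\|_{L^\infty}$. It satisfies $L\xi=\Qc(P\xi)$ in $\Omega$ and $\xi=g$ on $\pO$. Hence $\Lc(P\xi)=\Qc(P\xi)$. By \eqref{semi}, the map $u=u_0+P\xi+\nu(u_0,P\xi)$ is weakly harmonic. It is continuous on $\Ob$ and equals $f$ on $\pO$, so it is a classical solution.
\end{proof}

\begin{lemma}\label{dilate}
Let $\Omega$ be strictly star-shaped. Every $u\in\Harm(\Ob)$ is a uniform limit on $\Ob$ of nondegenerate elements of $\Harm(\Ob)$. Moreover, $\Harm(\Ob)$ is dense in $\Harm(\Omega)$.
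\end{lemma}

\begin{proof}
For $u\in\Harm(\Omega)$ and $0<s<1$, the map $u_s(x)=u(sx)$ belongs to $\Harm(\Ob)$. As $s\to1$, it converges to $u$ locally uniformly, and uniformly if $u\in\Harm(\Ob)$. The map $u_s$ is degenerate exactly when the Jacobi operator of $u$ has the Dirichlet eigenvalue $0$ on $s\Omega$. By the min-max principle and unique continuation, each Dirichlet eigenvalue is strictly monotone in $s$; compare \cite{Sm}. So $u_s$ is degenerate for at most countably many $s$.
\end{proof}

\subsection{Proof of Theorem \ref{theo2}}

Let $\{F_i\}$ be a dense sequence in $C(\Ob,N)$, and let $\{\mathcal O_j\}$ be a countable base of nonempty open sets of $\Harm(\Omega)$. Put $r_0=\delta_N/5$ and
\[
\Bc_i=\{f\in\Bc:\ \|f-F_i\|_{L^\infty(\pO)}<r_0\}.
\]
Let $\Gc_{ij}$ be the interior of the set of those $f\in\Bc_i$ which have a classical solution $u\in\mathcal O_j$ with $u\sim_{3r_0}F_i$.

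We claim that $\Gc_{ij}$ is dense in $\Bc_i$. Let $f\in\Bc_i$ and $0<\eps<r_0/3$. Extending the boundary homotopy $\Pc((1-s)F_i+sf)$, we obtain an extension $F$ of $f$ with $F\sim_{2r_0}F_i$. By Lemma \ref{dilate} there is $v\in\mathcal O_j\cap\Harm(\Ob)$. Since $\Ob$ is contractible and $N$ is connected, $F$ is homotopic to $v$. Theorem \ref{theo1} gives a map in $\mathcal O_j\cap\Harm(\Ob)$ which is $\sim_\eps F$. By Lemma \ref{dilate} and (b), there is then a nondegenerate
\[
u_0\in\mathcal O_j\cap\Harm(\Ob)\qquad\text{with}\qquad u_0\sim_{2\eps}F .
\]
By Proposition \ref{open}, all continuous data close to $u_0|_{\pO}$ have a classical solution $u\in\mathcal O_j$ with $u\sim_{3\eps}F$, and therefore with $u\sim_{3r_0}F_i$. For small $\eps$ these data lie in $\Bc_i$. Thus $u_0|_{\pO}\in\Gc_{ij}$. As $|u_0-f|<2\eps$ on $\pO$, the claim follows.

The sets $\Bc_i$ cover $\Bc$, so $\bigcup_i\Gc_{i1}$ is an open dense set of solvable data. By Baire's theorem,
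\[
\Gc=\bigcap_{i,j}\Big(\Gc_{ij}\cup\big(\Bc\setminus\overline{\Bc_i}\big)\Big)
\]
is a dense $G_\delta$ subset of $\Bc$.

Let $f\in\Gc$, and let $F$ be any continuous extension of $f$. Choose $i$ with $\|F-F_i\|_{L^\infty(\Omega)}<r_0$. Then $f\in\Bc_i$, so $f\in\Gc_{ij}$ for every $j$. Hence each $\mathcal O_j$ contains a classical solution $u$ with
\[
u\sim_{3r_0}F_i\sim_{2r_0}F .
\]
By (a) and (c), $u$ is homotopic to $F$ relative to $\pO$. This proves (2). The space $\Harm(\Omega)$ is metrizable and contains all constant maps, so a dense subset of it is infinite. This proves (1). \qed

\begin{thebibliography}{99}

\bibitem{Ar} N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, \emph{J. Math. Pures Appl.} 36 (1957), 235--249.

\bibitem{BBC} F. Bethuel, H. Brezis and J.-M. Coron, Relaxed energies for harmonic maps, in \emph{Variational Methods (Paris, 1988)}, Birkh\"auser, 1990, 37--52.

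\bibitem{BC} H. Brezis and J.-M. Coron, Large solutions for harmonic maps in two dimensions, \emph{Comm. Math. Phys.} 92 (1983), 203--215.

\bibitem{DWW} Z. Dai, H. Wang and W. Wang, Finiteness of singularities for higher-weight axially symmetric minimizers of the relaxed Dirichlet energy, arXiv:2611.07414.

\bibitem{DK} G. Diebou Yomgne and H. Koch, Dirichlet problem for weakly harmonic maps with rough data, \emph{Comm. Partial Differential Equations} 47 (2022).

\bibitem{ES} J. Eells and J. H. Sampson, Harmonic mappings of Riemannian manifolds, \emph{Amer. J. Math.} 86 (1964), 109--160.

\bibitem{Gr} M. Gromov, \emph{Partial Differential Relations}, Springer, 1986.

\bibitem{GHHLW} Q. Guo, X. Huang, Y. C. Huang, F. Lin and J. Wei, On Brezis Open Problem 3.1, arXiv:2606.08648.

\bibitem{Ha} R. S. Hamilton, \emph{Harmonic Maps of Manifolds with Boundary}, Lecture Notes in Math. 471, Springer, 1975.

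\bibitem{HL} R. Hardt and F.-H. Lin, A remark on $H^1$ mappings, \emph{Manuscripta Math.} 56 (1986), 1--10.

\bibitem{HKW} S. Hildebrandt, H. Kaul and K.-O. Widman, An existence theorem for harmonic mappings of Riemannian manifolds, \emph{Acta Math.} 138 (1977), 1--16.

\bibitem{JK1} W. J\"ager and H. Kaul, Uniqueness and stability of harmonic maps and their Jacobi fields, \emph{Manuscripta Math.} 28 (1979), 269--291.

\bibitem{JK2} W. J\"ager and H. Kaul, Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems, \emph{J. Reine Angew. Math.} 343 (1983), 146--161.

\bibitem{J1} J. Jost, The Dirichlet problem for harmonic maps from a surface with boundary onto a 2-sphere with nonconstant boundary values, \emph{J. Differential Geom.} 19 (1984), 393--401.

\bibitem{J2} J. Jost, \emph{Riemannian Geometry and Geometric Analysis}, Universitext, Springer.

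\bibitem{KW} H. Karcher and J. C. Wood, Non-existence results and growth properties for harmonic maps and forms, \emph{J. Reine Angew. Math.} 353 (1984), 165--180.

\bibitem{Ku} E. Kuwert, Minimizing the energy of maps from a surface into a 2-sphere with prescribed degree and boundary values, \emph{Manuscripta Math.} 83 (1994), 31--38.

\bibitem{La} P. D. Lax, A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations, \emph{Comm. Pure Appl. Math.} 9 (1956), 747--766.

\bibitem{Le} L. Lemaire, Applications harmoniques de surfaces riemanniennes, \emph{J. Differential Geom.} 13 (1978), 51--78.

\bibitem{Li1} X. Li, Optimal regularity of stable harmonic maps to spheres, arXiv:2608.20272.

\bibitem{Li2} X. Li, Isolated singularities of harmonic maps with generic boundary data, arXiv:2609.29994.

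\bibitem{Ma} B. Malgrange, Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution, \emph{Ann. Inst. Fourier} 6 (1956), 271--355.

\bibitem{Na} J. Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954), 383--396.

\bibitem{Ri1} T. Rivi\`ere, Everywhere discontinuous harmonic maps into spheres, \emph{Acta Math.} 175 (1995), 197--226.

\bibitem{Ri2} T. Rivi\`ere, Gauge symmetry breaking in the asymptotic analysis of self dual Yang--Mills--Higgs $SU(2)$ monopoles, arXiv:2604.06026.

\bibitem{SaU} J. Sacks and K. Uhlenbeck, The existence of minimal immersions of 2-spheres, \emph{Ann. of Math.} 113 (1981), 1--24.

\bibitem{ScU} R. Schoen and K. Uhlenbeck, Regularity of minimizing harmonic maps into the sphere, \emph{Invent. Math.} 78 (1984), 89--100.

\bibitem{Sm} S. Smale, On the Morse index theorem, \emph{J. Math. Mech.} 14 (1965), 1049--1055.

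\bibitem{So} A. Soyeur, The Dirichlet problem for harmonic maps from the disc into the 2-sphere, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 113 (1989), 229--234.

\bibitem{Te} R. Tevzadze, Solvability of backward stochastic differential equations with quadratic growth, \emph{Stochastic Process. Appl.} 118 (2008), 503--515.

\bibitem{Wh} B. White, Infima of energy functionals in homotopy classes of mappings, \emph{J. Differential Geom.} 23 (1986), 127--142.

\bibitem{Zi} D. Ziener, Nonconstant weakly harmonic maps with constant trace, arXiv:2609.14760.

\end{thebibliography}

\end{document}
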